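\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Ex}{\mathbb{E}}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{On Zarankiewicz's Problem for Intersection Hypergraphs of Convex Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Erd\H{o}s from 1964, a $d$-uniform hypergraph on $n$ vertices with no copy of $K^d_{t,\ldots,t}$ has $O(n^{d-1/t^{d-1}})$ hyperedges. Much stronger bounds are known for intersection hypergraphs of special shapes, such as boxes, pseudo-discs and simplices.

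We show that convexity alone suffices. If the hypergraph of intersecting $d$-tuples of $n$ arbitrary convex sets in $\R^d$ is $K^d_{t,\ldots,t}$-free, then it has $O_d(tn^{d-1})$ hyperedges, which is sharp in both $n$ and $t$. In fact, the number of intersecting $d$-tuples is at most $O_d(t)$ times the number of intersecting $(d-1)$-tuples. This extends the planar theorem of Fox and Pach to all dimensions. Even for $(d-1)$-dimensional simplices it improves the bound $O(n^{d-1+\epsilon})$ of Mustafa and Pach. We also prove the bound $O_{d,t}(n^{d-1})$ without convexity, for polyhedra with contractible intersections, no $d+1$ of which share a point.

The proof follows the holes in the union of a growing random subfamily, and uses Alexander duality to turn them into short cycles in the hypergraph.
\end{abstract}

\section{Introduction}

\subsection{Background}

\noindent\textbf{Zarankiewicz's problem for graphs.}
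How many edges can a $K_{t,t}$-free graph on $n$ vertices have? K\H{o}v\'ari, S\'os and Tur\'an~\cite{KST54} gave the bound $O_t(n^{2-1/t})$, and random graphs show that the true exponent tends to $2$ as $t$ grows. Planar intersection graphs behave very differently. Fox and Pach~\cite{FP08} proved that a $K_{t,t}$-free intersection graph of $n$ convex sets in the plane has $O_t(n)$ edges, and Hunter, Milojevi\'c, Sudakov and Tomon~\cite{HMST25} gave the optimal bound $O(tn)$.

Nothing of this kind holds in $\R^3$, where every graph is an intersection graph of convex polytopes, by a construction of Tietze~\cite{Tietze05}. To extend the planar theorem to $\R^d$, one has to replace pairs by $d$-tuples.

\medskip\noindent\textbf{Zarankiewicz's problem for hypergraphs.}
Let $K^r_{t,\ldots,t}$ be the complete $r$-partite $r$-uniform hypergraph with $t$ vertices in each part. Erd\H{o}s~\cite{Erdos64} showed that forbidding it in an $n$-vertex $r$-uniform hypergraph leaves room for only $O_{r,t}(n^{r-1/t^{r-1}})$ hyperedges. For semialgebraic hypergraphs of bounded complexity, the saving in the exponent can be made independent of $t$~\cite{Do18,TY24}. Bounds close to $n^{r-1}$ are known for semilinear hypergraphs~\cite{BCSTT21}. Chan, Keller and Smorodinsky~\cite{CKS24} studied $r$-partite intersection hypergraphs. They determined the order of magnitude for axis-parallel boxes, and proved the bound $O_r(tn^{r-1}(\log n)^{r-2})$ for $y$-monotone pseudo-discs. Chao, Dong, Liu, Shu and Wang~\cite{CDLSW26} then characterized the types of lower-dimensional boxes for which the answer is $\Theta_r(tn^{r-1})$.

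The work closest to ours is that of Mustafa and Pach~\cite{MP16}. They considered the intersecting $d$-tuples among $n$ simplices of dimension $d-1$ in $\R^d$, $d\geq 3$, and showed that in the absence of $K^d_{t,\ldots,t}$ there are $O(n^{d-1+\epsilon})$ of them, for every $\epsilon>0$. This is tight apart from the factor $n^{\epsilon}$.

Beyond the plane, all these geometric results concern objects described by a bounded number of parameters. For general convex sets in $\R^d$, $d\geq 3$, we are not aware of any published improvement of the exponent $d-1/t^{d-1}$.

\subsection{Our results}

Let $\F=\{A_v\}_{v\in V}$ be a finite family of sets, with repetitions allowed. A non-empty $\sigma\subseteq V$ is \emph{intersecting} if $A_\sigma=\bigcap_{v\in\sigma}A_v$ is non-empty. The intersecting $r$-subsets of $V$ form the \emph{intersection hypergraph} $H_r(\F)$, and we denote their number by $e_r(\F)$.

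\medskip\noindent\textbf{Intersection hypergraphs of convex sets.}
Our main theorem settles the problem for arbitrary convex sets, in every dimension.

\begin{theorem}\label{thm:convex}
Let $d,t\geq 2$, and let $\F$ be a family of $n$ convex sets in $\R^d$. If $H_d(\F)$ is $K^d_{t,\ldots,t}$-free, then
\[
e_d(\F)=O_d\big(t\cdot e_{d-1}(\F)\big)=O_d(tn^{d-1}).
\]
\end{theorem}

The bound is sharp for all $2\leq t\leq n/d$. Take $t-1$ hyperplanes orthogonal to the first axis and $\lfloor n/d\rfloor$ hyperplanes orthogonal to each of the other axes. This gives $(t-1)\lfloor n/d\rfloor^{d-1}$ hyperedges, no $t$ of which are pairwise disjoint.

As in~\cite{FP08,MP16}, all $d$-tuples of $\F$ are taken into account. In the partite model of~\cite{CKS24}, one is given several families and only their transversals count. Convexity alone cannot help in that model, since points on a circle and convex hulls of subsets of them realize every bipartite graph. The two models agree when each of the $d$ families consists of pairwise disjoint sets. In particular, Theorem~\ref{thm:convex} contains the case of $(d-1)$-dimensional boxes in distinct hyperplanes, to which the upper bound of~\cite{CDLSW26} is reduced.

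The uniformity $r=d$ is the critical one. Above it, the standard proof of the fractional Helly theorem~\cite{KL79} gives the answer. Below it, no saving in the exponent that is independent of $t$ is possible. We record these easy facts to complete the picture.

\begin{proposition}\label{prop:other}
The maximum of $e_r(\F)$, over families $\F$ of $n$ convex sets in $\R^d$ such that $H_r(\F)$ is $K^r_{t,\ldots,t}$-free, is
\begin{enumerate}
\item $\Theta_{d,r}(t^{r-d}n^d)$, if $2\leq d<r\leq t\leq n/d$;
\item $\Omega_{r,t}(n^{r-2/(t+1)})$, if $2\leq r<d$ and $t\geq 2$.
\end{enumerate}
\end{proposition}

\medskip\noindent\textbf{Intersection hypergraphs of non-convex objects.}
By a \emph{polyhedron} we mean a finite union of closed simplices. We call a finite family of polyhedra in $\R^d$ a \emph{simple good cover} if $A_\sigma$ is contractible for every intersecting $\sigma$, and no $d+1$ members share a point. An example is a family of piecewise linear discs in $\R^3$, of any complexity, in which two discs are disjoint or meet in an arc, three meet in at most one point, and four never meet.

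\begin{theorem}\label{thm:top}
Let $d,t\geq 2$, and let $\F$ be a simple good cover with $n$ members in $\R^d$. If $H_d(\F)$ is $K^d_{t,\ldots,t}$-free, then $e_d(\F)=O_{d,t}(e_{d-1}(\F))=O_{d,t}(n^{d-1})$.
\end{theorem}

\medskip\noindent\textbf{Dense subfamilies.}
Both results rest on the following structure theorem, which is the main step of the paper.

\begin{theorem}\label{thm:dense}
For every $d\geq 2$ there is $\gamma>0$ with the following property. Let $\F$ be a finite family of convex sets or a simple good cover in $\R^d$, with $e_d(\F)=\lambda\, e_{d-1}(\F)>0$. Then some subfamily $\F'\subseteq\F$ satisfies
\[
|\F'|\geq\gamma\lambda \qquad\text{and}\qquad e_d(\F')\geq\gamma|\F'|^d .
\]
\end{theorem}

For graphs, the strategy of first finding a dense piece and then a biclique inside it is developed in~\cite{HMST25}. Our way of finding the dense piece is different. Sample the sets with probability about $1/\lambda$. The union of the sample has about as many holes as there are hyperedges in the sample, and most holes correspond to cycles of bounded size. We show that when the sampling probability grows by a factor $K$, most holes break into $\Omega(K^d)$ holes, just as the cells of a hyperplane arrangement do. A dimension count then shows that the cycles inside one hole are drawn from a pool of $O(\lambda^d)$ hyperedges, and such a small pool must contain a dense piece.

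\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:holes} sets up the correspondence between holes and cycles. Theorems~\ref{thm:dense} and~\ref{thm:top} are proved in Section~\ref{sec:dense}, and Theorem~\ref{thm:convex} in Section~\ref{sec:convex}. The appendix contains the proofs of two geometric lemmas and of Proposition~\ref{prop:other}.

\section{Holes and Their Cycles}\label{sec:holes}

Throughout, $d\geq 2$, and $\F=\{A_v\}_{v\in V}$ is a family of non-empty convex sets or a simple good cover in $\R^d$. A \emph{hyperedge} is an intersecting $d$-subset of $V$. We write $m=e_d(\F)$ and assume $m>0$. We let $\omega\geq d$ be the largest size of an intersecting set. For $R\subseteq V$, put $U_R=\bigcup_{v\in R}A_v$, and let $e_r(R)$ be the number of intersecting $r$-subsets of $R$.

In the convex case we may assume that the sets are polytopes in general position (see Appendix~\ref{app}). Then every non-empty $A_\sigma$ has a unique lowest point with respect to the last coordinate, which we denote by $x_\sigma$.

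\subsection{Holes as homology classes}

\begin{definition}
A \emph{hole} of $R\subseteq V$ is a bounded connected component of $\R^d\setminus U_R$. The number of holes of $R$ is denoted by $\hol(R)$. If $h$ is a hole of $R$ and $R\subseteq R'$, then the holes of $R'$ contained in $h$ are its \emph{subholes} in $R'$, and $a(h,R')$ is their number.
\end{definition}

We use homology over $\mathbb F_2$, so chains are sets and addition is symmetric difference. Let $\N[R]$ be the nerve of $R$, that is, the simplicial complex of its intersecting subsets. A \emph{cycle in $R$} is a set $z$ of hyperedges contained in $R$, such that each $(d-1)$-subset of $R$ lies in an even number of members of $z$. The \emph{boundaries of $R$} are the sums of cycles $\partial\pi$, where $\pi$ is an intersecting $(d+1)$-subset of $R$ and $\partial\pi$ is the set of its $d$-subsets. Cycles modulo boundaries form the $(d-1)$-st homology group of $\N[R]$.

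Fix a continuous map $f$ from $\N[V]$ to $\R^d$ that sends each simplex $\rho_0\subset\cdots\subset\rho_j$ of the barycentric subdivision into $A_{\rho_0}$. For a simple good cover, $f$ is constructed skeleton by skeleton, using contractibility. For convex polytopes, we map $\rho$ to $x_\rho$ and extend affinely. Note that $f(\N[R])\subseteq U_R$.

For a cycle $z$ and a point $x$ outside its image $f(z)$, let $w_z(x)\in\mathbb F_2$ be the winding number of $f(z)$ around $x$. The function $w_z$ is constant on each component of $\R^d\setminus f(z)$ and vanishes on the unbounded one.

\begin{lemma}\label{lem:duality}
The map $z\mapsto w_z$ is a linear surjection from the cycles in $R$ onto the $\mathbb F_2$-valued functions on the set of holes of $R$. Its kernel is the space of boundaries of $R$. Consequently,
\begin{equation}\label{eq:holes}
e_d(R)-e_{d-1}(R)-e_{d+1}(R)\leq \hol(R)\leq e_d(R).
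\end{equation}
\end{lemma}

\begin{proof}
The map $f$ sends the closed barycentric star of $v$ in $\N[R]$ into $A_v$. The stars and the sets $A_v$ form two covers with the same nerve and with contractible intersections. By the nerve theorem (see~\cite{BKRR23}), $f\colon\N[R]\to U_R$ induces isomorphisms in homology. By Alexander duality (see~\cite[Section~3.3]{Hatcher02}), winding numbers identify the $(d-1)$-st homology group of $U_R$ with the functions on the bounded components of its complement. Finally, the dimension of the space of cycles is between $e_d(R)-e_{d-1}(R)$ and $e_d(R)$, and that of the space of boundaries is at most $e_{d+1}(R)$.
\end{proof}

General position is not needed here, so~\eqref{eq:holes} holds for every finite family of convex polytopes.

\subsection{Reduced cycles}

We need a canonical cycle in each homology class. It comes from the next lemma, a form of Wegner's sweeping argument~\cite{Wegner75}. Given a linear order on the hyperedges, say that $u\in V\setminus\sigma$ \emph{kills} the hyperedge $\sigma$ if $\sigma\cup\{u\}$ is intersecting and $\sigma$ is the largest of its $d$-subsets.

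\begin{lemma}\label{lem:order}
The hyperedges can be linearly ordered so that:
\begin{enumerate}
\item each hyperedge is killed by at most $\omega$ vertices;
\item for every $R\subseteq V$, the largest hyperedge of every non-empty boundary of $R$ is killed by a vertex of $R$.
\end{enumerate}
In particular, $e_{d+1}(\F)\leq\omega m$.
\end{lemma}

For a simple good cover any order works, as there are no intersecting $(d+1)$-sets. The convex case is proved in Appendix~\ref{app}. We fix such an order.

A cycle in $R$ is \emph{reduced in $R$} if no vertex of $R$ kills any of its hyperedges. The reduced cycles form a vector space, and each homology class contains exactly one of them. Indeed, if $u\in R$ kills $\sigma\in z$, then adding $\partial(\sigma\cup\{u\})$ to $z$ removes $\sigma$ and otherwise affects only smaller hyperedges. Repeating this step must end with a reduced cycle. Uniqueness follows from Lemma~\ref{lem:order}(2).

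\begin{definition}
The \emph{cycle of a hole} $y$ of $R$, denoted $z_R(y)$, is the reduced cycle in $R$ whose winding number is $1$ on $y$ and $0$ on the other holes of $R$.

For a hole $h$ of $R$ and for $R'\supseteq R$, let $Z(h,R')$ be the space of reduced cycles in $R'$ whose winding number vanishes on $\R^d\setminus(U_{R'}\cup h)$. Let $Y_k(h,R')$ be the set of hyperedges that belong to some $z\in Z(h,R')$ with $|z|\leq k$.
\end{definition}

The cycles of the subholes of $h$ form a basis of $Z(h,R')$, so this space has dimension $a(h,R')$.

\begin{lemma}\label{lem:rank}
Let $h$ be a hole of $R$, and let $R\subseteq R'\subseteq R''$.
\begin{enumerate}
\item $|Y_k(h,R')|\leq k\cdot a(h,R')$.
\item If $z\in Z(h,R')$ and no vertex of $R''\setminus R'$ kills a hyperedge of $z$, then $z\in Z(h,R'')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among the members of $Z(h,R')$ of size at most $k$, choose a maximal linearly independent set. It has at most $a(h,R')$ elements, and every other such member is contained in their union. This proves (1). Part (2) follows from the definition, since $w_z$ does not depend on the set in which $z$ is viewed.
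\end{proof}

One more fact about convex sets will be used in Section~\ref{sec:convex}. It is also proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:top}
In the convex case, the highest point of the closure of a hole $y$ of $R$ is $x_\sigma$ for some hyperedge $\sigma=\sigma(y)\subseteq R$. Distinct holes of $R$ give distinct hyperedges $\sigma(y)$.
\end{lemma}

\section{Finding a Dense Subfamily}\label{sec:dense}

In this section we prove Theorems~\ref{thm:dense} and~\ref{thm:top}. A \emph{$q$-sample} of a set contains each element independently with probability $q$. To couple different samples of $V$, we give the vertices independent uniform labels in $[0,1]$, and let $R_q$ be the set of vertices with label at most $q$. By~\eqref{eq:holes},
\begin{equation}\label{eq:upper}
\Ex[\hol(R_q)]\leq q^dm.
\end{equation}

\subsection{Most holes have short cycles}

The next proof compares deleting a vertex with inserting one, in the manner of~\cite{CS89,GW01}.

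\begin{lemma}\label{lem:short}
Let $k\geq 1$ be an integer and suppose $k\omega q\leq 1/2$. The expected number of holes of $R_q$ whose cycle has at least $k$ hyperedges is at most $(2d+1)k^{-1/d}q^dm$.
\end{lemma}

\begin{proof}
Write $R=R_q$. The \emph{head} of a cycle consists of its $k$ largest hyperedges, or of all of them if there are fewer. We count pairs $(y,v)$ in which $y$ is a hole of $R$ and $v$ is a vertex of the head of $z_R(y)$. Since $k$ hyperedges span at least $k^{1/d}$ vertices, it suffices to bound the expected number of pairs by $(2d+1)q^dm$.

For such a pair, put $R^-=R\setminus\{v\}$, and let $y^-$ be the component of $\R^d\setminus U_{R^-}$ that contains $y$.

\medskip\noindent\textbf{Case A: $y^-$ is unbounded or contains another hole of $R$.}
Fix $v$, and let $\deg(v)$ be the number of hyperedges in $R$ that contain it. Group the holes of $R$ according to the component of $\R^d\setminus U_{R^-}$ in which they lie. Let $s_0$ be the size of the group in the unbounded component, and let $s_1,s_2,\ldots$ be the sizes of the other non-empty groups.

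The cycles in $R^-$ have codimension at most $\deg(v)$ among the cycles in $R$. Their winding numbers are constant on each group and vanish on the first. By Lemma~\ref{lem:duality},
\[
s_0+\sum_{j\geq 1}(s_j-1)\leq\deg(v).
\]
Hence $v$ is in at most $2\deg(v)$ pairs of Case~A. Their total number is at most $2d\,e_d(R)$, whose expectation is $2d\,q^dm$.

\medskip\noindent\textbf{Case B: $y^-$ is a hole of $R^-$, and $y$ is its only subhole in $R$.}
The cycles $z=z_R(y)$ and $z^-=z_{R^-}(y^-)$ have the same winding numbers on the holes of $R$, so $z+z^-$ is a boundary of $R$. The head of $z$ has a hyperedge $\tau$ containing $v$, and $\tau\in z+z^-$.

Let $\sigma$ be the largest hyperedge of $z+z^-$. By Lemma~\ref{lem:order}(2), it is killed by a vertex of $R$. Since $z$ is reduced in $R$, we have $\sigma\in z^-$. Since $z^-$ is reduced in $R^-$, the killer is $v$. The two cycles agree above $\sigma$, and $\tau<\sigma$, so fewer than $k$ hyperedges of $z^-$ are larger than $\sigma$. Thus $v$ kills a hyperedge in the head of $z^-$.

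The pair $(y^-,v)$ determines $y$. For a fixed set $R^-$, there are at most $k\omega\hol(R^-)$ pairs $(y^-,v)$ in which $v$ kills a hyperedge in the head of the cycle of $y^-$. Also, $\Pr[R_q=R^-\cup\{v\}]=\frac{q}{1-q}\Pr[R_q=R^-]$ for $v\notin R^-$. So the expected number of pairs of Case~B is at most
\[
\frac{q}{1-q}\,k\omega\,\Ex[\hol(R_q)]\leq q^dm. \qedhere
\]
\end{proof}

\subsection{Most holes break into many subholes}

Fix $p>0$ and put $M=p^dm$. We call the vertices of $R_p$ \emph{old} and the other vertices \emph{new}.

For large $K$, the sample $R_{Kp}$ contains about $K^iM$ hyperedges with at most $i$ new vertices. The next lemma says that far fewer holes have cycles made only of such hyperedges. The reason is that no vertex belongs to all the hyperedges of a non-empty cycle.

\begin{lemma}\label{lem:old}
Let $0\leq i\leq d-1$ and $1\leq K\leq 1/p$. The expected number of holes of $R_{Kp}$ whose cycle has at most $i$ new vertices in each hyperedge is at most $4^dK^{i-1}M$.
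\end{lemma}

\begin{proof}
Condition on $R_{Kp}$. Its vertices are then old independently, with probability $1/K$. Let $z$ be the cycle of a hole and fix $\sigma\in z$. For each $v\in\sigma$, fix another hyperedge $\sigma_v\in z$ that contains $\sigma\setminus\{v\}$. These $d+1$ hyperedges span at most $2d$ vertices.

If each of them has at most $i$ new vertices, then $\sigma$ contains an old vertex $v$, and $\sigma_v$ contains $d-i$ old vertices other than $v$. The probability that at least $d-i+1$ of the spanned vertices are old is at most $4^dK^{-(d-i+1)}$. Multiplying by the bound $K^dM$ from~\eqref{eq:upper} gives the lemma.
\end{proof}

So a hole with $\Omega(K^i)$ subholes usually has one whose cycle contains a hyperedge with at least $i+1$ new vertices. In a larger sample the number of such hyperedges grows like $K^{i+1}$, and Lemma~\ref{lem:rank} forces the number of subholes to grow as fast. This raises the exponent from $0$ to $d$, one step at a time.

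\begin{proposition}\label{prop:growth}
For every $0\leq i\leq d$ and $0<\epsilon\leq 1$ there is $c=c(d,i,\epsilon)\in(0,1]$ such that the following holds. If $K\geq 1$ and $Kp\omega\leq c$, then the expected number of holes $h$ of $R_p$ with $a(h,R_{Kp})<cK^i$ is at most $\epsilon M$.
\end{proposition}

\begin{proof}
We use induction on $i$.

\medskip\noindent\textbf{Induction basis: $i=0$.}
Take $c=\epsilon$. Condition on $R_p$ and fix a point in a hole $h$. If $h$ has no subhole, then one of the at most $\omega$ sets that contain this point is in $R_{Kp}$. This has probability at most $Kp\omega\leq\epsilon$. Now apply~\eqref{eq:upper}.

\medskip\noindent\textbf{Induction step: from $i$ to $i+1$.}
Let $c_0=c(d,i,\epsilon/5)$ and $K_0=5\cdot4^d/(c_0\epsilon)$. Choose an integer $k$ with $(2d+1)k^{-1/d}K_0^d\leq\epsilon/5$, and put
\[
c=\min\Big\{c_0,\ \frac{\epsilon}{5kK_0^{i+1}}\Big\}.
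\]
If $K\leq K_0$ then $cK^{i+1}\leq 1$, and the argument for the basis applies. Assume $K>K_0$. We describe five classes of holes $h$ of $R_p$, each of expected size at most $\epsilon M/5$. The first three refer to the subholes of $h$ in $R_{K_0p}$.
\begin{enumerate}
\item There are fewer than $c_0K_0^i$ subholes. The bound is the induction hypothesis.
\item Some subhole has a cycle with at least $k$ hyperedges. The bound follows from Lemma~\ref{lem:short}, which applies as $k\omega K_0p\leq kc\leq 1/2$.
\item There are at least $c_0K_0^i$ subholes, and every hyperedge in their cycles has at most $i$ new vertices. By Lemma~\ref{lem:old}, the expected number of such $h$ is at most $4^dM/(c_0K_0)=\epsilon M/5$.
\end{enumerate}
For every other hole $h$ there is a cycle $z_h\in Z(h,R_{K_0p})$ of size at most $k$ that contains a hyperedge with at least $i+1$ new vertices. Choose $z_h$ by a rule that depends only on $R_p$, $R_{K_0p}$ and $h$.
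\begin{enumerate}
\setcounter{enumi}{3}
\item A vertex of $R_{Kp}$ kills a hyperedge of $z_h$. Conditioned on $R_p$ and $R_{K_0p}$, this has probability at most $k\omega Kp\leq\epsilon/5$.
\item We have $a(h,R_{Kp})<cK^{i+1}$, and some hyperedge of $Y_k(h,R_{Kp})$ with at least $i+1$ new vertices is contained in $R_{K_0p}$. For this class, condition on $R_p$ and $R_{Kp}$ instead. The new vertices of $R_{Kp}$ then belong to $R_{K_0p}$ independently, with probability $\frac{K_0-1}{K-1}\leq\frac{K_0}{K}$. By Lemma~\ref{lem:rank}(1), $h$ is in the class with probability at most $kcK^{i+1}(K_0/K)^{i+1}\leq\epsilon/5$.
\end{enumerate}
If $h$ is in none of the first four classes, then $z_h\subseteq Y_k(h,R_{Kp})$ by Lemma~\ref{lem:rank}(2). Hence every hole with $a(h,R_{Kp})<cK^{i+1}$ is in one of the five classes.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:dense} and~\ref{thm:top}}

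\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $c=c(d,d,1/8)$ be given by Proposition~\ref{prop:growth}. Choose an integer $k$ with $(2d+1)k^{-1/d}\leq c/16$, and put
\[
K=\frac{16dk}{c},\qquad L=\lceil 2^{d+9}kK^d\rceil,\qquad \delta=\frac{c}{4kKL}.
\]
These constants depend only on $d$. Let $p=4/\lambda$. If $p\omega>\delta$, then $\omega>\delta\lambda/4$ of the sets share a point. They span $\binom{\omega}{d}\geq(\omega/d)^d$ hyperedges, and we are done. So assume $p\omega\leq\delta$, and put $M=p^dm$.

\medskip\noindent\textbf{Step 1: Many holes contain a short cycle on new vertices.}
By~\eqref{eq:holes} and Lemma~\ref{lem:order},
\[
\Ex[\hol(R_p)]\geq M-\frac{M}{p\lambda}-p\omega M\geq \frac M2 .
\]
Call a hole of $R_{Kp}$ \emph{inner} if its cycle has at most $k$ hyperedges and no old vertex. Conditioned on $R_{Kp}$, a cycle with at most $k$ hyperedges has an old vertex with probability at most $dk/K=c/16$. Together with Lemma~\ref{lem:short}, this shows that the expected number of holes of $R_{Kp}$ that are not inner is at most $cK^dM/8$.

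Thus, in expectation, at most $M/8$ holes of $R_p$ have $cK^d$ or more subholes, none of them inner. By Proposition~\ref{prop:growth}, at most $M/8$ have fewer than $cK^d$ subholes. So the expected number of holes of $R_p$ with an inner subhole is at least $M/4$.

\medskip\noindent\textbf{Step 2: Fixing one hole.}
Given $R=R_p$, the set $S=R_{Kp}\setminus R$ is a $q$-sample of $V\setminus R$, where $q=(K-1)p/(1-p)\leq Kp$. Let $S_1,\ldots,S_L$ be independent $q$-samples of $V\setminus R$, and let $S'$ be their union. For a hole $h$ of $R$, define
\[
g(h)=\Pr_S[h\text{ has an inner subhole in }R\cup S],\qquad \bar a(h)=\Ex_{S'}[a(h,R\cup S')].
\]
When $R$ is random too, $R\cup S'$ is a sample of $V$ with probability at most $p+(1-p)Lq\leq LKp$. By Step~1 and~\eqref{eq:upper},
\[
\Ex_R\sum_h\Big(g(h)-\frac18-\frac{\bar a(h)}{16(LK)^d}\Big)\geq\frac M4-\frac M8-\frac M{16}>0 .
\]
Hence we can fix a set $R$ and a hole $h$ of $R$ with
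\begin{equation}\label{eq:fixed}
g(h)\geq\frac18\qquad\text{and}\qquad \bar a(h)\leq16(LK)^d.
\end{equation}
For each $S\subseteq V\setminus R$, let $z(S)$ be the cycle of some inner subhole of $h$ in $R\cup S$, and put $z(S)=\emptyset$ if there is none. Thus $z(S)\in Z(h,R\cup S)$, $|z(S)|\leq k$, and all the vertices of $z(S)$ are in $S$.

\medskip\noindent\textbf{Step 3: The cycles $z(S)$ come from a small pool of hyperedges.}
For a hyperedge $\sigma\subseteq V\setminus R$, let $\mu_\sigma=\Pr[\sigma\in z(S\cup\sigma)]$, so that $\Pr[\sigma\in z(S)]=q^d\mu_\sigma$. Let $X$ be the set of these hyperedges with $\mu_\sigma>1/(4L)$, and let $\bar X$ be the set of the remaining ones. Since $\sum_\sigma q^d\mu_\sigma\leq k$,
\begin{equation}\label{eq:pool}
|X|\leq 4kLq^{-d}.
\end{equation}

Fix $\sigma\in\bar X$, and let $E_j$ be the event $\sigma\in z(S_j\cup\sigma)$. Condition on a value of $S_j$ for which $E_j$ holds. The probability that another event $E_l$ holds is at most $L\mu_\sigma\leq1/4$. The probability that another sample $S_l$ contains a vertex that kills a hyperedge of $z(S_j\cup\sigma)$ is at most $k\omega Lq\leq1/4$. If neither happens, then $E_j$ is the only one of the events that holds, and $\sigma\in Y_k(h,R\cup S'\cup\sigma)$ by Lemma~\ref{lem:rank}(2). Summing over $j$,
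\[
\Pr[\sigma\in Y_k(h,R\cup S'\cup\sigma)]\geq L\mu_\sigma/2 .
\]
The set $S'$ is a sample with probability $1-(1-q)^L\geq Lq/2$. Therefore, by Lemma~\ref{lem:rank}(1) and~\eqref{eq:fixed},
\[
\sum_{\sigma\in\bar X}\Big(\frac{Lq}{2}\Big)^d\,\frac{L\mu_\sigma}{2}\leq\Ex\,|Y_k(h,R\cup S')|\leq16k(LK)^d .
\]
This gives $\sum_{\sigma\in\bar X}q^d\mu_\sigma\leq2^{d+5}kK^d/L\leq1/16$. So $z(S)$ meets $\bar X$ with probability at most $1/16$, and by~\eqref{eq:fixed},
\begin{equation}\label{eq:cycle}
\Pr[\text{some non-empty cycle in $S$ is a subset of $X$}]\geq\frac1{16}.
\end{equation}

\medskip\noindent\textbf{Step 4: The pool contains a dense piece.}
Let $s=1/(128kLq)$, and note that $s=\Omega_d(\lambda)$. As long as some $(d-1)$-set lies in at least one and at most $s$ of the remaining hyperedges of $X$, remove these hyperedges as one group. Let $X'$ be what is left.

Suppose $X'=\emptyset$. A non-empty cycle $z\subseteq X$ contains two hyperedges of the first group that it meets, because the corresponding $(d-1)$-set lies in no hyperedge of a later group. There are at most $s|X|$ pairs of hyperedges from a common group, and each pair spans $d+1$ vertices. By~\eqref{eq:pool}, the probability that $S$ contains such a pair is at most $s|X|q^{d+1}\leq1/32$. This contradicts~\eqref{eq:cycle}, so $X'\neq\emptyset$.

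We claim that a $j$-set $\rho$ that lies in some $\sigma\in X'$ lies in at least $s^{d-j}/(d-j)!$ hyperedges of $X'$. This is clear for $j=d$. For $j<d$, pick $v\in\sigma\setminus\rho$. More than $s$ vertices $u$ complete $\sigma\setminus\{v\}$ to a hyperedge of $X'$. Apply the claim for $j+1$ to each set $\rho\cup\{u\}$, and observe that each hyperedge is counted at most $d-j$ times.

Let $T$ be the set of vertices covered by $X'$. The case $j=0$ gives $|X'|\geq s^d/d!$. The case $j=1$ and~\eqref{eq:pool} give $|T|\leq d!\,|X|/s^{d-1}=O_d(s)$. Also $|T|>s$. So $|T|=\Omega_d(\lambda)$ and $e_d(T)=\Omega_d(|T|^d)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Take $\F'$ from Theorem~\ref{thm:dense}. As $H_d(\F')$ is $K^d_{t,\ldots,t}$-free, the bound of Erd\H{o}s~\cite{Erdos64} gives $\gamma|\F'|^d=O_{d,t}(|\F'|^{d-1/t^{d-1}})$. Hence $|\F'|=O_{d,t}(1)$, and so $\lambda=O_{d,t}(1)$.
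\end{proof}

\begin{remark}
The assumption that no $d+1$ members of a simple good cover share a point was used only to obtain Lemma~\ref{lem:order}. We leave open whether it can be dropped from Theorem~\ref{thm:top}, and what the optimal dependence on $t$ in that theorem is.
\end{remark}

\section{Intersection Hypergraphs of Convex Sets}\label{sec:convex}

The last proof also gives Theorem~\ref{thm:convex} with a constant $O_{d,t}(1)$ in place of $O_d(t)$. For the linear dependence on $t$, we replace the bound of Erd\H{o}s by the following statement. Its planar case is due to Fox, Pach and T\'oth~\cite{FPT10}.

\begin{proposition}\label{prop:blowup}
For every $d\geq2$ and $\alpha>0$ there is $\beta>0$ such that the following holds. If $\F$ is a family of $n$ convex sets in $\R^d$ with $e_d(\F)\geq\alpha n^d$, then $H_d(\F)$ contains $K^d_{t,\ldots,t}$ for some $t\geq\beta n$.
\end{proposition}

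We reduce it to the density theorem for semialgebraic hypergraphs of Fox, Gromov, Lafforgue, Naor and Pach.

\begin{theorem}[\cite{FGLNP12}; see also {\cite[Theorem~1.1]{FPS16}}]\label{thm:semi}
For every semialgebraic set $\Phi\subseteq(\R^\ell)^d$ and every $\alpha>0$ there is $\beta>0$ with the following property. If $P_1,\ldots,P_d\subset\R^\ell$ are finite and $|\Phi\cap\prod_jP_j|\geq\alpha\prod_j|P_j|$, then there are $P_j'\subseteq P_j$ with $|P'_j|\geq\beta|P_j|$ and $\prod_jP'_j\subseteq\Phi$.
\end{theorem}

\subsection{Replacing convex sets by polytopes with few vertices}

For $v\in V$ and $D\subseteq V$, define
\[
P(v,D)=\conv\{x_\rho:\ v\in\rho\subseteq D\cup\{v\},\ \rho\text{ is intersecting}\}.
\]
This polytope is contained in $A_v$ and has at most $2^{|D|}$ vertices. We look for a set $D$ of bounded size such that many $d$-tuples of these polytopes still intersect.

\begin{definition}
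An \emph{array} of length $N$ consists of $dN$ distinct vertices $v_{j,l}$, arranged in $d$ rows and $N$ columns, such that every choice of one entry from each row is a hyperedge, and no $d+1$ entries form an intersecting set. We write $C_l$ for the set of entries of column $l$, $C_J=\bigcup_{l\in J}C_l$, and $C$ for the set of all entries.
\end{definition}

Note that if $\sigma$ is a hyperedge in an array, then $x_\sigma$ does not lie in $U_{C\setminus\sigma}$.

\begin{lemma}\label{lem:array}
There is $N=N(d)$ such that every array of length $N$ contains a hyperedge $\sigma$ with $\bigcap_{v\in\sigma}P(v,C\setminus\sigma)\neq\emptyset$.
\end{lemma}

We first deduce from Proposition~\ref{prop:growth} that a few columns separate the points $x_\sigma$ into many classes.

\begin{claim}\label{claim:separate}
Let $\eta=(32d)^{-d}/8$. Suppose that $b$ is large in terms of $d$, and that $N$ is large in terms of $b$ and $d$. Then every array of length $N$ has a set $J$ of at most $b$ columns with the following property: at least $\eta b^d$ components of $\R^d\setminus U_{C_J}$ contain a point $x_\sigma$, where $\sigma$ is a hyperedge whose vertices lie in $d$ distinct columns outside $J$.
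\end{claim}

\begin{proof}
We apply Section~\ref{sec:dense} to the subfamily indexed by $C$. It has $\omega=d$, $m\geq N^d$, $e_{d-1}(C)\leq(dN)^{d-1}$ and $e_{d+1}(C)=0$. Let $p=b/(32dN)$, so that $M=p^dm\geq8\eta b^d$. For large $b$, \eqref{eq:holes} gives
\[
\Ex[\hol(R_p)]\geq M-(b/32)^{d-1}\geq M/2.
\]
Let $c=c(d,d,1/8)$ and $K=16d/c$. For large $N$ we have $Kp\omega\leq c$.

Let $J$ be the set of columns that meet $R_p$. Call a hyperedge \emph{spoiled} if it has two vertices in one column or a vertex in a column of $J$. There are $O_d(N^{d-1})$ hyperedges of the first kind. Conditioned on $\sigma\subseteq R_{Kp}$, the probability that $\sigma$ is of the second kind is at most $d/K+d^2p$. So for large $N$, the expected number of spoiled hyperedges in $R_{Kp}$ is at most $cK^dM/8$.

Each of the following classes of holes of $R_p$ has expected size at most $M/8$.
\begin{itemize}
\item Holes with fewer than $cK^d$ subholes in $R_{Kp}$, by Proposition~\ref{prop:growth}.
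\item Holes with at least $cK^d$ subholes $y$, all with $\sigma(y)$ spoiled, by Lemma~\ref{lem:top}.
\item All holes, in the event that $|R_p|>b$. By~\eqref{eq:holes} and Markov's inequality, their expected number is at most $\sum_\sigma p^d\Pr[\,|R_p|>b\mid\sigma\subseteq R_p]\leq M(d+b/32)/b$.
\end{itemize}
Hence there is an outcome with $|R_p|\leq b$ in which at least $M/8\geq\eta b^d$ holes $h$ have a subhole $y$ with $\sigma=\sigma(y)$ not spoiled. The point $x_\sigma$ lies in the closure of $h$ and outside $U_{C_J}\supseteq U_{R_p}$, so it lies in $h$. Points in different holes of $R_p$ are in different components of $\R^d\setminus U_{C_J}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:array}]
Fix $b$ that is large enough for Claim~\ref{claim:separate} and satisfies $\eta b^d>d^d(b+1)^{d-1}$.

\medskip\noindent\textbf{Passing to a homogeneous array.}
For columns $\mathbf l=(l_1<\cdots<l_d)$ and a row pattern $\kappa\in\{1,\ldots,d\}^d$, let $\sigma(\kappa,\mathbf l)=\{v_{\kappa_1,l_1},\ldots,v_{\kappa_d,l_d}\}$. For each set $J$ of at most $b$ columns, number the components of $\R^d\setminus U_{C_J}$ by $1,2,\ldots$. By~\eqref{eq:holes}, there are at most $(db)^d+1$ of them. For $\mathbf l$ disjoint from $J$, let $\chi(\kappa,\mathbf l,J)$ be the number of the component that contains $x_{\sigma(\kappa,\mathbf l)}$, or $0$ if $\sigma(\kappa,\mathbf l)$ is not a hyperedge.

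Color each set of at most $b+d$ columns by the list of values of $\chi$, over all $\kappa$ and all splittings of the set into $\mathbf l$ and $J$. If $N$ is large, Ramsey's theorem gives a subarray, as long as we wish, in which $\chi(\kappa,\mathbf l,J)$ depends only on $\kappa$, on $|J|$, and on the \emph{position vector}
\[
g=(g_1,\ldots,g_d),\qquad g_j=|\{l\in J: l<l_j\}|.
\]
Since $P(v,D)$ increases with $D$, it suffices to treat this subarray.

Apply Claim~\ref{claim:separate} to it, and let $b'\leq b$ be the size of the resulting set $J$. There are $d^d$ row patterns. So for some $\kappa$, the function $F(g)$ that gives $\chi(\kappa,\mathbf l,J)$ for $|J|=b'$ takes more than $(b+1)^{d-1}$ non-zero values on its domain $0\leq g_1\leq\cdots\leq g_d\leq b'$. Fix this $\kappa$. By homogeneity for $J=\emptyset$, every $\sigma(\kappa,\mathbf l)$ is a hyperedge.

For each $j$ there is a vector $g^j$ such that $g^j$ and $g^j+\mathbf 1_j$ are in the domain and
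\begin{equation}\label{eq:jump}
F(g^j)\neq F(g^j+\mathbf 1_j),
\end{equation}
where $\mathbf 1_j$ is the $j$-th unit vector. Otherwise $F$ would not depend on its $j$-th coordinate, and would take at most $(b+1)^{d-1}$ values.

\medskip\noindent\textbf{Separating a grid of points.}
Let $s$ be large in terms of $b$ and $d$. Choose intervals $I_1<\cdots<I_d$ of $2s$ columns each, with at least $b$ other columns before, between and after them. In each interval, call the columns alternately \emph{odd} and \emph{even}. Consider the $s^d$ \emph{grid points} $x_{\sigma(\kappa,\mathbf l)}$, where each $l_j$ is an odd column of $I_j$.

For each $j$, choose a set $J_j$ of $b'-1$ columns outside the intervals, such that the number of its columns before $I_i$ is $g^j_i$ for $i\leq j$, and $g^j_i-1$ for $i>j$. This is possible because $g^j+\mathbf 1_j$ is in the domain of $F$. If $l$ is an even column of $I_j$, then the position vector of $\mathbf l$ with respect to $J_j\cup\{l\}$ is $g^j$ when $l_j<l$, and $g^j+\mathbf 1_j$ when $l_j>l$.

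Let $D=C_{J_1\cup\cdots\cup J_d}$. By~\eqref{eq:jump}, for any two grid points there is an even column $l$ such that they lie in different components of $\R^d\setminus U_{D\cup C_l}$. By Lemma~\ref{lem:duality}, some cycle in $D\cup C_l$ has different winding numbers around them. So they are already separated by $f(\N[D\cup C_l])$.

\medskip\noindent\textbf{Shrinking the sets.}
Let $\Q$ be the family of the polytopes $Q_v=A_v$ for $v\in D$, and $Q_v=P(v,D\cup C_l)$ for $v$ in an even column $l$. Its union contains no grid point. It contains $f(\N[D\cup C_l])$ for every even column $l$, since $f$ maps a simplex $\rho_0\subset\cdots\subset\rho_i$ into $Q_v$ for any $v\in\rho_0$. Hence the grid points lie in distinct components of its complement, and~\eqref{eq:holes} gives $e_d(\Q)\geq s^d-1$.

Only $O_{b,d}(s^{d-1})$ of the $d$-tuples of $\Q$ contain a vertex of $D$ or two vertices of one column. So there is a set $\sigma$ of vertices from $d$ distinct even columns with $\bigcap_{v\in\sigma}Q_v\neq\emptyset$. For $v\in\sigma$ we have $Q_v\subseteq P(v,C\setminus\sigma)$, which proves the lemma.
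\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:convex}}

\begin{proof}[Proof of Proposition~\ref{prop:blowup}]
Take $N$ from Lemma~\ref{lem:array}, and put $\alpha'=\alpha^{N^d}/2$. Fill a $d\times N$ table with independent uniformly random vertices. By $d$ applications of Jensen's inequality, one for each row, the probability that every choice of one entry from each row is a hyperedge is at least $\alpha^{N^d}$.

Since $e_{d+1}(\F)\leq\omega n^d$, the probability that two entries coincide, or that $d+1$ distinct entries form an intersecting set, is at most $2(dN)^{d+1}\omega/n$. If this quantity exceeds $\alpha'$, then $\omega=\Omega_{d,\alpha}(n)$, and $\omega$ sets with a common point give $K^d_{t,\ldots,t}$ with $t=\lfloor\omega/d\rfloor$. So assume that the table is an array with probability at least $\alpha'$.

By Lemma~\ref{lem:array}, there are $d$ positions in the table whose entries serve as $\sigma$ with probability at least $\alpha''=\alpha'(dN)^{-d}$. By averaging, we can fix the other entries so that this probability is still at least $\alpha''$. Let $D$ be the set of fixed entries. Then at least $\alpha''n^d$ tuples $(v_1,\ldots,v_d)\in V^d$ satisfy
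\begin{equation}\label{eq:meet}
P(v_1,D)\cap\cdots\cap P(v_d,D)\neq\emptyset .
\end{equation}

Encode $v$ by a list of $2^{dN}$ points whose convex hull is $P(v,D)$, with one more coordinate that makes the codes distinct. By the Tarski--Seidenberg theorem, \eqref{eq:meet} is a semialgebraic condition on the codes, and it depends only on $d$. Theorem~\ref{thm:semi} gives sets $V_1,\ldots,V_d\subseteq V$ of size at least $\beta'n$, with $\beta'=\beta'(d,\alpha)>0$, such that~\eqref{eq:meet} holds on $V_1\times\cdots\times V_d$.

Choose pairwise disjoint subsets of these sets, each of size $t=\lfloor\beta'n/d\rfloor$. As $P(v,D)\subseteq A_v$, they span a copy of $K^d_{t,\ldots,t}$ in $H_d(\F)$. If this value of $t$ is $0$, we take a single hyperedge instead.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Write $e_d(\F)=\lambda\,e_{d-1}(\F)$. Theorem~\ref{thm:dense} gives a subfamily $\F'$ with $|\F'|\geq\gamma\lambda$ and $e_d(\F')\geq\gamma|\F'|^d$. By Proposition~\ref{prop:blowup} with $\alpha=\gamma$, the hypergraph $H_d(\F')$ contains a complete $d$-partite subhypergraph with parts of size at least $\beta\gamma\lambda$. Hence $\beta\gamma\lambda<t$, that is, $\lambda=O_d(t)$.
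\end{proof}

\appendix

\section{Auxiliary Results on Convex Sets}\label{app}

\noindent\textbf{General position.}
The following changes do not affect which subsets of $V$ are intersecting. Choose a point in each non-empty $A_\sigma$, and replace each $A_v$ by the convex hull of the chosen points that it contains. Then take the Minkowski sum of each set with a small cube. By compactness, the empty intersections stay empty, and the others now have interior points. Both properties survive a small perturbation of the facet hyperplanes.

So we may assume that the facet hyperplanes of all the polytopes together are generic: any $d$ of them meet in a single point, no $d+1$ of them meet, and the vertices of their arrangement have distinct heights. Each $x_\sigma$ is then a vertex of this arrangement.

For $x=x_\sigma$, let $B(x)$ be the set of those $v$ for which $A_v$ has a facet hyperplane through $x$. Since $x$ is a vertex of $A_\sigma$ and lies on exactly $d$ hyperplanes, $B(x)\subseteq\sigma$ and $1\leq|B(x)|\leq d$. For every non-empty $\rho$ with $x\in A_\rho$,
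\begin{equation}\label{eq:basis}
x_\rho=x\ \text{ if }\ B(x)\subseteq\rho,\qquad\text{and $x_\rho$ is lower than $x$ otherwise.}
\end{equation}
Indeed, in the first case $A_\rho$ coincides with $A_\sigma$ near $x$, and in the second case $x$ is not a vertex of $A_\rho$.

\begin{proof}[Proof of Lemma~\ref{lem:order} for convex sets]
Fix a linear order on $V$. Order the hyperedges by the height of $x_\sigma$. When $x_\sigma=x_{\sigma'}$, put $\sigma<\sigma'$ if the first element of their symmetric difference belongs to $\sigma$.

Suppose that $u$ kills $\sigma$, and let $\pi=\sigma\cup\{u\}$. By~\eqref{eq:basis}, some $d$-subset of $\pi$ has lowest point $x_\pi$, and none has a higher one. So $x_\sigma=x_\pi\in A_u$. At most $\omega$ sets contain $x_\sigma$, which proves (1).

For (2), write a non-empty boundary of $R$ as $z=\partial\Gamma$, where $\Gamma$ is a set of intersecting $(d+1)$-subsets of $R$. Choose $\Gamma$ so that the highest of the points $x_\pi$, $\pi\in\Gamma$, is as low as possible, and call this point $x$. The set $G=\{v\in R\setminus B(x): x\in A_v\}$ is non-empty. Let $u$ be its first element.

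For each $\pi\in\Gamma$ with $x_\pi=x$ and $u\notin\pi$, add to $\Gamma$, modulo $2$, all the $(d+1)$-subsets of $\pi\cup\{u\}$. This removes $\pi$, preserves $\partial\Gamma$, and otherwise affects only sets that contain $u$ and whose lowest point is not above $x$. We may therefore assume that every $\pi\in\Gamma$ with $x_\pi=x$ contains $u$. By the choice of $x$, at least one such $\pi$ remains.

For this $\pi$, the hyperedge $\sigma=\pi\setminus\{u\}$ has $x_\sigma=x$, by~\eqref{eq:basis}. Any member of $\Gamma$ that contains $\sigma$ has lowest point $x$, hence contains $u$, and so equals $\pi$. Thus $\sigma\in z$. No hyperedge of $z$ has its lowest point above $x$.

A hyperedge in $R$ with lowest point $x$ consists of $B(x)$ and a subset of $G$. Among such hyperedges, those that avoid $u$ are larger than those that contain it. So the largest hyperedge $\sigma^*$ of $z$ has lowest point $x$ and avoids $u$. The other $d$-subsets of $\sigma^*\cup\{u\}$ contain $u$ and have their lowest point not above $x$. Hence $u$ kills $\sigma^*$.
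\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:top}]
The closure of $y$ is a union of bounded closed cells of the arrangement. So it has a unique highest point $x$, which is a vertex of the arrangement. Let $\sigma=\{v\in R: x\in A_v\}$. None of these sets contains $x$ in its interior.

Take affine coordinates $\xi_1,\ldots,\xi_d$ with origin $x$, in which the $d$ hyperplanes through $x$ are the coordinate hyperplanes. With suitable signs, each $A_v$, $v\in\sigma$, is given near $x$ by the inequalities $\xi_j\geq0$, $j\in G_v$, where the sets $G_v$ are non-empty and pairwise disjoint. Let $G_0$ be the set of the remaining indices. Near $x$, the complement of $U_R$ coincides with the cone
\[
\Lambda=\R^{G_0}\times\prod_{v\in\sigma}\big(\R^{G_v}\setminus[0,\infty)^{G_v}\big).
\]
The intersection of $\Lambda$ with a small coordinate cube around $x$ is connected. So $y$ coincides with $\Lambda$ near $x$, and $x$ is in the closure of no other hole.

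Since $x$ is the unique highest point, the closure of $\Lambda$ contains no line through $x$. This forces $G_0=\emptyset$ and $|G_v|=1$ for all $v\in\sigma$. Hence $|\sigma|=d$, and $\Lambda$ is the negative orthant. Near $x$, the set $A_\sigma$ is the opposite orthant, whose lowest point is $x$. By convexity, $x=x_\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:other}]
In both constructions below, we add isolated points if needed to obtain exactly $n$ sets.

\medskip\noindent\emph{Proof of (1).}
If $H_r(\F)$ is $K^r_{t,\ldots,t}$-free, then $\omega<rt$. By~\eqref{eq:basis}, every intersecting $r$-set has a $d$-subset $\sigma$ with the same lowest point, and its other $r-d$ members contain $x_\sigma$. Hence $e_r(\F)\leq n^d(rt)^{r-d}$.

For the lower bound, take $\lfloor n/(dt)\rfloor$ hyperplanes orthogonal to each axis, and repeat each of them $t$ times. Each point of the resulting grid is the intersection of at least $\binom{t}{r-d+1}t^{d-1}=\Omega_r(t^r)$ of the $r$-tuples, so $e_r(\F)=\Omega_{d,r}(t^{r-d}n^d)$. In a copy of $K^r_{t,\ldots,t}$, the members orthogonal to a given axis either lie in one part or are all copies of one hyperplane. In both cases there are at most $t$ of them. The copy would thus have at most $dt<rt$ vertices, which is impossible.

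\medskip\noindent\emph{Proof of (2).}
Let $n'=\lfloor n/r\rfloor$. The probabilistic deletion method gives a $K_{t,t}$-free bipartite graph $G\subseteq\{1,\ldots,n'\}^2$ with $\Omega_{r,t}(n^{2-2/(t+1)})$ edges. For $(i,j)\in G$, let $p_{ij}=(i,j,i^2-j^2)\in\R^3$, and put
\[
B_i=\conv\{p_{ij}:(i,j)\in G\},\qquad B'_j=\conv\{p_{ij}:(i,j)\in G\},
\]
where $j$ varies in the first set and $i$ in the second. The sets $B_i$ lie in parallel planes, and so do the sets $B'_j$. Apart from the points $p_{ij}$, each $B_i$ lies strictly below the surface $\xi_3=\xi_1^2-\xi_2^2$, and each $B'_j$ lies strictly above it. So $B_i$ meets $B'_j$ exactly when $(i,j)\in G$.

Multiply all these sets by $\R^{d-3}$. For each of $r-2\leq d-3$ of the additional axes, add $n'$ distinct hyperplanes orthogonal to it. The resulting intersection hypergraph is $r$-partite, with hyperedge set $G\times\{1,\ldots,n'\}^{r-2}$. It is $K^r_{t,\ldots,t}$-free and has $\Omega_{r,t}(n^{r-2/(t+1)})$ hyperedges.
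\end{proof}

\end{document}
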